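\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{S^{n-1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\ldiv}{ldiv}
\DeclareMathOperator{\divv}{div}

\title{The sharp constant in the approximation of the Euclidean ball\\ by polytopes with $N$ facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the least volume of the symmetric difference between the unit ball of $\R^n$ and a polytope with at most $N$ facets, up to a factor $1+o(1)$ as $n\to\infty$, uniformly in $N\ge n+1$. Random polytopes are asymptotically optimal. In particular $\ldiv_{n-1}\to 0.968\ldots/(\pi e)$, as conjectured by Hoehner and Kur. We also prove that $N\to\infty$ congruent caps of total measure $\lambda$ cover at most a fraction $1-e^{-\lambda}+o(1)$ of a high-dimensional sphere, and we determine $\divv_{n-1}$ up to an additive $o(1)$. The main tool is a sharp anti-concentration inequality for Gaussian maxima with arbitrary correlations.
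\end{abstract}

\section{Introduction}

Let $B^n$ be the Euclidean unit ball and $\sigma$ the uniform probability measure on $\Sn$. For $N\ge n+1$ put
\[
\delta(n,N)=\inf\Big\{\frac{|P\triangle B^n|}{|B^n|}:\ P\subset\R^n\text{ a polytope with at most $N$ facets}\Big\}.
\]

\subsection*{Known results}

Ludwig \cite{Lud} proved that $\mathcal F_n=\lim_{N\to\infty}N^{2/(n-1)}\delta(n,N)$ exists. She showed that the number
\begin{equation}\label{eq:ldiv}
\ldiv_{n-1}=\frac2n\,(n|B^n|)^{-2/(n-1)}\mathcal F_n=\frac{1+o(1)}{\pi e}\,\mathcal F_n
\end{equation}
governs the same problem for every $C^2$ convex body of positive curvature. Ludwig, Sch\"utt and Werner \cite{LSW} proved $\mathcal F_n\ge c>0$. Kur \cite{Kur} obtained the lower bound $1/4$. His main theorem, proved by a random construction, is that for $N\ge n^n$
\[
\delta(n,N)\le\big(\kappa+O(n^{-1/2})\big)N^{-2/(n-1)},\qquad
\kappa=\int_0^1\frac{1-2^{-t}}t\,dt+\int_1^\infty\frac{2^{-t}}t\,dt=0.968\ldots
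\]
Gorodzha, Hoehner and Kur \cite{GHK} recently improved the lower bound, so that the best known estimates were
\[
\log2-o(1)\le\mathcal F_n\le\kappa+o(1).
\]
Hoehner and Kur \cite[Conjecture 1]{HK2} conjectured that the upper bound is sharp.

For exponentially many facets, Kur \cite[\S2.1--2.2]{Kur} conjectured that $\lim_n\delta(n,c^n)$ exists for $c\ge10$, and that $\delta(n,N)\to1$ if $N\le2^n$. Let $N_\eps(n)$ be the least $N$ with $\delta(n,N)\le\eps$. For fixed $\eps\in(0,1)$ it is known that $\log N_\eps(n)$ has order $n$ and that $\liminf_n N_\eps(n)^{1/n}\ge(1+\eps)/(2\sqrt\eps)$; see \cite{GHK}.

\subsection*{New results}

Let $\med(s)$ be the median of the gamma distribution with density $x^{s-1}e^{-x}/\Gamma(s)$. Define
\[
\Psi(\tau)=1-2e^{-\med(1+\tau)},\qquad \tau(n,N)=\frac1{N^{2/(n-1)}-1}.
\]
The function $\Psi$ is an increasing homeomorphism from $(0,\infty)$ onto $(0,1)$. We check in Section~\ref{sec:main} that $\Psi(\tau)/\tau\to\kappa$ as $\tau\to0$.

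\begin{theorem}\label{thm:main}
\[
\lim_{n\to\infty}\ \sup_{N\ge n+1}\ \Big|\frac{\delta(n,N)}{\Psi(\tau(n,N))}-1\Big|=0.
\]
\end{theorem}

The following statements are immediate consequences.

\begin{corollary}
Let $n\to\infty$.
\begin{enumerate}
\item[(a)] If $N^{1/n}\to\infty$, then $\delta(n,N)=(\kappa+o(1))N^{-2/(n-1)}$. Hence $\mathcal F_n\to\kappa$ and, by \eqref{eq:ldiv}, $\ldiv_{n-1}\to\kappa/(\pi e)$.
\item[(b)] If $N^{1/n}\to c\in(1,\infty)$, then $\delta(n,N)\to\Psi\big(1/(c^2-1)\big)$.
\item[(c)] For every $\eps\in(0,1)$ we have $N_\eps(n)^{1/n}\to\sqrt{1+1/\Psi^{-1}(\eps)}$.
\end{enumerate}
\end{corollary}

Part (a) proves the Hoehner--Kur conjecture. Part (b) proves the first of the two conjectures of Kur above. It disproves the second, since $\delta(n,2^n)\to\Psi(1/3)\approx0.28$.

The method also solves the partial covering problem for the sphere. Erd\H os, Few and Rogers \cite{EFR} showed that very small congruent caps of total measure $1$ cover at most a fraction of about $0.923$ in high dimensions (see \cite[Remark 1]{HK2}). Hoehner and Kur conjectured that random caps are asymptotically optimal; this is the limit assertion in \cite[Conjecture 4.2]{HK1}. In \cite{HK2} they proved it for antipodal configurations of total measure $1$ with $\log N=o(\sqrt n)$. We need no symmetry and no bound on $N$.

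\begin{theorem}\label{thm:cover}
Fix $\lambda>0$, and let $N=N_n\to\infty$ at any rate as $n\to\infty$. The largest measure of a union of $N$ caps in $\Sn$, each of measure $\lambda/N$, tends to $1-e^{-\lambda}$.
\end{theorem}

Finally, Gruber \cite{Gru} proved that, with $d=n-1$,
\begin{equation}\label{eq:gruber}
\lim_{N\to\infty}N^{2/d}\min|P\setminus B^n|=\tfrac12\divv_d\,(n|B^n|)^{1+2/d},
\end{equation}
where the minimum is over polytopes $P\supset B^n$ with at most $N$ facets, and $\divv_d$ is the Dirichlet--Voronoi (quadratic quantization) constant. The best known estimate was $\divv_d=(d+\log d)/(2\pi e)+O(1)$ \cite{HK1}. Zador's random bound (\cite{Zad}; see also \cite[Corollary 1.3]{HK1}) is
\begin{equation}\label{eq:zador}
\divv_d\le\Gamma(1+2/d)\,|B^d|^{-2/d}.
\end{equation}
We show that it is sharp up to $o(1)$.

\begin{theorem}\label{thm:div}
With $\gamma_{\rm E}$ denoting Euler's constant,
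\[
\divv_d=\frac{d+\log(\pi d)-2\gamma_{\rm E}}{2\pi e}+o(1).
\]
\end{theorem}

Our proofs give no useful rate for the $o(1)$ terms.

\subsection*{Method}

All three theorems rest on the following inequality. It says that a Gaussian maximum is asymptotically at least as spread out as a Gumbel variable of scale $1/\beta$.

\begin{theorem}\label{thm:gauss}
For all $a\ge0$ and $\eps>0$ there is $\beta_0$ with the following property. Let $(X_1,\dots,X_m)$ be a centred Gaussian vector of any length with unit variances. Let $\beta\ge\beta_0$ and $h_1,\dots,h_m\le\beta$. Then
\[
\PP(X_i\le h_i-a/\beta\ \ \forall i)\ \ge\ \PP(X_i\le h_i\ \ \forall i)^{e^a}-\eps .
\]
\end{theorem}

Independent variables with $h_i=\beta$ show that the exponent $e^a$ is optimal. The theorem is an asymptotically sharp inequality of the type introduced by Nazarov \cite{Naz}.

Section~\ref{sec:pos} proves an exact inequality for nonnegative correlations, using the Brownian representation of entropy (F\"ollmer; see \cite{Leh}). Section~\ref{sec:near} shows that the coordinates which compete for the maximum are almost nonnegatively correlated. This is analogous to Talagrand's positivity principle for spin glasses \cite{Pan,Tal}. That principle requires a perturbation of the process, which we cannot afford, so we give a different argument. Interpolation for two coupled copies is also a technique from spin glass theory \cite{Tal}. Section~\ref{sec:gauss} combines the two facts, and Section~\ref{sec:sphere} transfers the result to the sphere.

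The link between polytopes, partial coverings and Gaussian inequalities was pointed out in \cite{HK1,HK2}. The reduction in \cite{HK2} is global. Ours takes place in small neighbourhoods on the sphere, and so does not restrict $N$. The upper bound in Theorem~\ref{thm:main} uses a variant of Kur's random construction.

We write $\varphi$ and $\Phi$ for the standard normal density and distribution function.

\section{Nonnegative correlations}\label{sec:pos}

Put
\[
\omega(x)=\frac{\Phi(x)\log(1/\Phi(x))}{\varphi(x)},\qquad \chi(h)=\sup_{x\le h}\frac1{\omega(x)}.
\]
The continuous function $1/\omega(x)$ tends to $0$ as $x\to-\infty$ and is asymptotic to $x$ as $x\to+\infty$. Hence $\chi$ is finite and $\chi(h)/h\to1$ as $h\to\infty$.

\begin{proposition}\label{prop:pos}
Let $X$ be a centred Gaussian vector in $\R^m$ with covariance $R$, where $R_{ii}=1$ and $R_{ij}\ge0$. Let $F(c)=\PP(X_i\le c_i\ \forall i)$. If all $c_i\le h$ and $s\ge0$, then
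\[
F(c_1-s,\dots,c_m-s)\ge F(c)^{\exp(s\chi(h))}.
\]
\end{proposition}

\begin{proof}
Replacing $R$ by $(1-\eps)R+\eps\,\Id$ and letting $\eps\to0$, we may assume that $R$ is nonsingular. We prove that for all $c\in\R^m$
\begin{equation}\label{eq:diff}
\sum_i\omega(c_i)\,\partial_iF(c)\le F(c)\log\frac1{F(c)}.
\end{equation}
Then $\Lambda(s)=-\log F(c_1-s,\dots,c_m-s)$ satisfies $\Lambda'\le\chi(h)\Lambda$, and the proposition follows.

The density $p$ of $X$ satisfies $\sum_jR_{ij}\partial_jp(x)=-x_ip(x)$. Therefore, for $b\in\R^m$,
\begin{equation}\label{eq:cheb}
\frac{\sum_jR_{ij}\partial_jF(b)}{F(b)}=-\E[X_i\mid X\le b]\ \ge\ -\E[X_i\mid X_i\le b_i]=\frac{\varphi(b_i)}{\Phi(b_i)}.
\end{equation}
To justify the inequality, note that $(X_j-R_{ij}X_i)_j$ is independent of $X_i$. Since $R_{ij}\ge0$, the function $x\mapsto\PP(X_j\le b_j\ \forall j\ne i\mid X_i=x)$ is nonincreasing. Reweighting a law on $\R$ by a nonincreasing function does not increase its mean.

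Let $Z_t$ be a Brownian motion with covariance $tR$ and density $p_t$. For $t<1$ set
\[
g(t,x)=F\Big(\frac{c-x}{\sqrt{1-t}}\Big),\qquad g_i=-\partial_{x_i}g\ge0.
\]
The bounded positive martingale $Y_t=g(t,Z_t)$ starts at $F(c)$ and converges to $\mathbf 1\{Z_1\le c\}$ as $t\to1$. Apply It\^o's formula to the bounded process $Y_t\log Y_t$, localize, and use \eqref{eq:cheb}:
\begin{equation}\label{eq:ito}
\begin{aligned}
F(c)\log\frac1{F(c)}&=\frac12\int_0^1\E\sum_{i,j}\frac{R_{ij}\,g_ig_j}{g}(t,Z_t)\,dt\\
&\ge\frac12\sum_i\int_0^1\E\Big[g_i(t,Z_t)\,\frac\varphi\Phi\Big(\frac{c_i-Z_{t,i}}{\sqrt{1-t}}\Big)\Big]\frac{dt}{\sqrt{1-t}}.
\end{aligned}
\end{equation}
Let $\Sigma_i=\{z\le c:z_i=c_i\}$. Then $g_i(t,x)=\int_{\Sigma_i}p_{1-t}(z-x)\,dz$ and $\partial_iF(c)=\int_{\Sigma_i}p_1(z)\,dz$. Given $Z_1=z$, the coordinate $Z_{t,i}$ has law $N(tz_i,t(1-t))$. So for every measurable $f\ge0$,
\[
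\E[g_i(t,Z_t)f(Z_{t,i})]=\partial_iF(c)\;\E f\big(tc_i+\sqrt{t(1-t)}\,\zeta\big),\qquad\zeta\sim N(0,1).
\]
Thus the last line of \eqref{eq:ito} equals $\sum_i\tilde\omega(c_i)\partial_iF(c)$ for a function $\tilde\omega$ that depends on neither $m$ nor $R$. When $m=1$, both \eqref{eq:cheb} and \eqref{eq:ito} are equalities. This identifies $\tilde\omega=\omega$ and proves \eqref{eq:diff}.
\end{proof}

\section{Near-maximizers are almost nonnegatively correlated}\label{sec:near}

Consider finitely many affine functions $\ell_i(z)=\ip{u_i}z-b_i$ on a Euclidean space, with $|u_i|=1$. Put
\[
M(z)=\max_i\ell_i(z),\qquad S_L(z)=\{i:\ell_i(z)\ge M(z)-L\}.
\]
Let $I(z)$ be the least maximizing index, and let $U(z)=u_{I(z)}$. The function $M$ is convex and $1$-Lipschitz. The vector $U(z)$ is a subgradient of $M$ at $z$, and equals $\nabla M(z)$ almost everywhere. Throughout this section we assume
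\begin{equation}\label{eq:hyp}
z\sim N(0,T\,\Id),\qquad \E\max_i\ip{u_i}z\le3T.
\end{equation}
The letters $G,G',G''$ denote independent standard Gaussian vectors.

\begin{proposition}\label{prop:near}
For all $L,\eta,\rho>0$ there is $T_0=T_0(L,\eta,\rho)$ such that \eqref{eq:hyp} with $T\ge T_0$ implies
\[
\PP\big(\exists\, i,j\in S_L(z):\ \ip{u_i}{u_j}<-\eta\big)\le\rho.
\]
\end{proposition}

We use Sudakov's inequality \cite[Theorem 3.18]{LT} in the following form. A finite set $V$ with $\E\max_{v\in V}\ip vG\le W$ contains an $\eps$-net of size at most $\exp(CW^2/\eps^2)$, where $C$ is absolute. We also need three elementary estimates.

\begin{lemma}\label{lem:three}
\begin{enumerate}
\item[(a)] Let $0\le k\le T$. If $\E[\tilde z\mid z]=(1-k/T)z$ and $\E M(\tilde z)\le\E M(z)$, then $\E[M(\tilde z)-\ell_{I(z)}(\tilde z)]\le3k$.
\item[(b)] The width $W_L(z)=\E_G\max_{i\in S_L(z)}\ip{u_i}G\ge0$ satisfies $\E W_L(z)\le L+2$.
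\item[(c)] Let $D(x,v)=M(x+v)-M(x)-\ip v{U(x)}$. Then $0\le D(x,v)\le2|v|$, and $D$ is $2$-Lipschitz in $v$. For fixed $y,v$ and $K>0$ we have $\E D(y+\sqrt KG,v)\le|v|^2/\sqrt K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\ell_{I(z)}(\tilde z)=M(z)-\ip{U(z)}{z-\tilde z}$, and $\E\ip{U(z)}{z-\tilde z}=(k/T)\,\E\ip{U(z)}z\le3k$.

(b) Take $G$ independent of $z$. Then $M(z+G)\ge M(z)-L+\max_{i\in S_L(z)}\ip{u_i}G$. The vector $z+G$ has the law of $cz$ with $c=\sqrt{1+1/T}$, and $M(cz)\le M(z)+(c-1)\max_i\ip{u_i}z$. Hence $\E W_L(z)\le L+3T(c-1)\le L+2$.

(c) The first assertions are clear. The smooth function $f(y)=\E M(y+\sqrt KG)$ has gradient $\E U(y+\sqrt KG)$. Differentiating the Gaussian density gives
\[
\partial_v^2f(y)=K^{-1/2}\,\E\big[\ip v{U(y+\sqrt KG)}\ip vG\big]\le|v|^2/\sqrt K.
\]
Now apply Taylor's formula to $f(y+v)-f(y)-\ip v{\nabla f(y)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:near}]
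For $\lambda>0$ define
\[
\Theta(z,z')=\max_{i,j}\big[\ell_i(z)+\ell_j(z')-\lambda\ip{u_i}{u_j}\big]-M(z)-M(z')\ \in[-\lambda,\lambda].
\]
For $0\le K\le T$, the \emph{$K$-coupling} is
\[
z=y+\sqrt KG,\qquad z'=y+\sqrt KG',\qquad z''=y+\sqrt KG'',
\]
where $y\sim N(0,(T-K)\Id)$ is independent of $G,G',G''$. Under this coupling put
\[
q(K)=\E\ip{U(z)}{U(z')}=\E\big|\E[U(z)\mid y]\big|^2\in[0,1].
\]

\medskip\noindent\emph{Step 1. Under any $K$-coupling, $\E\Theta(z,z)\le\E\Theta(z,z')$.}

Write $R_{ij}=\ip{u_i}{u_j}$. For $\nu>0$ let
\[
f(z,z')=\frac1\nu\log\sum_{i,j}e^{\nu(\ell_i(z)+\ell_j(z')-\lambda R_{ij})}.
\]
Let $\pi_{ij}$ be the probability weights proportional to the summands, with marginals $p_i$ and $p'_j$. The cross-covariance of $z$ and $z'$ is $(T-K)\Id$, and their individual laws do not depend on $K$. The Gaussian interpolation formula therefore gives
\[
\frac{d}{dK}\E f(z,z')=-\E\sum_l\partial_{z_l}\partial_{z'_l}f=-\nu\,\E\sum_{i,j}(\pi_{ij}-p_ip'_j)R_{ij}.
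\]
Now $\log(\pi_{ij}/(p_ip_j'))$ has the form $\alpha_i+\alpha'_j-\nu\lambda R_{ij}$, and the matrix $(\pi_{ij}-p_ip_j')$ has zero row and column sums. Hence
\[
-\nu\lambda\sum_{i,j}(\pi_{ij}-p_ip'_j)R_{ij}=\sum_{i,j}(\pi_{ij}-p_ip'_j)\log\frac{\pi_{ij}}{p_ip'_j}\ge0.
\]
So $\E f(z,z')$ is nondecreasing in $K$. Compare with $K=0$ and let $\nu\to\infty$.

\medskip\noindent\emph{Step 2. Under the $K$-coupling, $\E\Theta(z,z')\le-\lambda q(K)+e(\lambda,K)$, where $e$ depends only on $\lambda,K$ and tends to $0$ as $K\to\infty$ for fixed $\lambda$.}

Since $\Theta\ge-\lambda$, an optimal pair $(i,j)$ has $i\in S_{2\lambda}(z)$. For each $i$,
\[
\max_j[\ell_j(z')-\lambda R_{ij}]=M(z'-\lambda u_i)=M(z')-\lambda\ip{u_i}{U(z')}+D(z',-\lambda u_i).
\]
Put $D^*=\max_{i\in S_{2\lambda}(z)}D(z',-\lambda u_i)$, so that $D^*\le2\lambda$. Then
\begin{align*}
\Theta(z,z')&\le M(z-\lambda U(z'))-M(z)+D^*\\
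&=-\lambda\ip{U(z)}{U(z')}+D(z,-\lambda U(z'))+D^*.
\end{align*}
By Lemma~\ref{lem:three}(c), applied conditionally on $(y,z')$, the middle term has mean at most $\lambda^2/\sqrt K$.

Let $\eps\in(0,1)$. By Lemma~\ref{lem:three}(b), the event $W_{2\lambda}(z)\le(2\lambda+2)/\eps$ has probability at least $1-\eps$. On this event $\{u_i:i\in S_{2\lambda}(z)\}$ contains an $\eps$-net of size at most $Q=\exp(C(2\lambda+2)^2/\eps^4)$. Condition on $(y,z)$, bound the maximum over the net by the sum, and use Lemma~\ref{lem:three}(c) again. This gives $\E D^*\le4\lambda\eps+Q\lambda^2/\sqrt K$. So we may take
\[
e(\lambda,K)=\inf_{0<\eps<1}\big[4\lambda\eps+(Q+1)\lambda^2/\sqrt K\big].
\]

\medskip\noindent\emph{Step 3. For $0<k\le T$, the negative part satisfies $\E\,\Theta(z,z)_-\le6k+\lambda q(k)$.}

Use the $k$-coupling, and test $\Theta(z,z)$ with the pair $(I(z'),I(z''))$:
\[
-\Theta(z,z)\le[M(z)-\ell_{I(z')}(z)]+[M(z)-\ell_{I(z'')}(z)]+\lambda\ip{U(z')}{U(z'')}.
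\]
Take the conditional expectation given $(y,z)$. The two brackets are nonnegative, and the last term becomes $\lambda|\E[U(z')\mid y]|^2\ge0$. The resulting upper bound is nonnegative, so it also bounds $\Theta(z,z)_-$. Each bracket has mean at most $3k$ by Lemma~\ref{lem:three}(a), since $\E[z\mid z']=(1-k/T)z'$.

\medskip\noindent\emph{Step 4. Choice of scales.}

Steps 1--3 give, for $0<k,K\le T$,
\[
\E\,\Theta(z,z)_+\le6k+\lambda\big(q(k)-q(K)\big)+e(\lambda,K).
\]
Let $\mathcal B$ be the event in the proposition. If $\lambda\ge4L/\eta$, then $\Theta(z,z)\ge\lambda\eta-2L\ge\lambda\eta/2$ on $\mathcal B$. Hence
\begin{equation}\label{eq:scales}
\PP(\mathcal B)\le\frac2\eta\Big(\frac{6k}\lambda+q(k)-q(K)+\frac{e(\lambda,K)}\lambda\Big).
\end{equation}
Fix an integer $r\ge6/(\eta\rho)$ and put $k_0=1$. Given $k_s$, let $\lambda_s=\max(4L/\eta,6rk_s)$, and choose $k_{s+1}>k_s$ with $e(\lambda_s,k_{s+1})\le\lambda_s/r$. These numbers depend only on $L,\eta,\rho$. For $T\ge T_0:=k_r$, average \eqref{eq:scales} over $(k,\lambda,K)=(k_s,\lambda_s,k_{s+1})$, $0\le s<r$. The terms with $q$ telescope, and we obtain $\PP(\mathcal B)\le6/(\eta r)\le\rho$.
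\end{proof}

\section{Proof of Theorem~\ref{thm:gauss}}\label{sec:gauss}

Put $T=\beta^2$ and write $X_i=\ip{u_i}z/\beta$, with $|u_i|=1$ and $z\sim N(0,T\,\Id)$. Use the notation of Section~\ref{sec:near} with $b_i=\beta h_i\le T$. We must show that
\[
\PP(M(z)\le-a)\ge\PP(M(z)\le0)^{e^a}-\eps.
\]
We may assume $\PP(M(z)\le0)\ge\eps$, and so $\PP(\max_iX_i\le\beta)\ge\eps$. The Gaussian Poincar\'e inequality gives $\operatorname{Var}(\max_iX_i)\le1$. By Chebyshev's inequality, $\E\max_iX_i\le\beta+\eps^{-1/2}\le2\beta$ for large $\beta$. Thus $\E\max_i\ip{u_i}z\le2T$.

Let $\rho\in(0,1)$, and let $\zeta\sim N(0,1)$ be independent of everything else. First choose $t\ge1$ so large that
\[
\rho t>a,\qquad \frac t{(\rho t-a)^2}\le\rho,\qquad \chi\big((1+2\rho)\sqrt t\big)\le(1+3\rho)\sqrt t .
\]
Then put $L=3t/\rho$, and choose $\eta>0$ with $\PP(\sqrt{t\eta}\,|\zeta|>\rho)\le\rho$. These choices depend only on $a$ and $\rho$.

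Write $z=y+\sqrt t\,G$, with $y\sim N(0,(T-t)\Id)$ independent of $G$. Call $y$ \emph{good} if $\ip{u_i}{u_j}\ge-\eta$ for all $i,j\in S_L(y)$. For large $T$ we have $\E\max_i\ip{u_i}y\le2T\le3(T-t)$. By Proposition~\ref{prop:near}, $y$ is then good with probability at least $1-\rho$. Define
\[
\mathcal J(y)=\{i\in S_L(y):\ell_i(y)\ge-(1+\rho)t\},\qquad M_*=\max_{i\in\mathcal J(y)}\ell_i(z)\le M(z),
\]
with $\max\emptyset=-\infty$.

\medskip\noindent\emph{Discarding the other indices.}
We have $\E[y\mid z]=(1-t/T)z$, and $\E M(y)\le\E M(z)$ by convexity. Lemma~\ref{lem:three}(a) and Markov's inequality give $\PP(I(z)\notin S_L(y))\le3t/L=\rho$.

Next condition on a value of $z$ with $M(z)>-a$, and let $i=I(z)$. Then $\ell_i(y)$ is normal with variance at most $t$ and mean
\[
(1-t/T)M(z)-(t/T)b_i\ge-a-t.
\]
So $\ell_i(y)<-(1+\rho)t$ has conditional probability at most $t/(\rho t-a)^2\le\rho$. Since $M_*=M(z)$ whenever $I(z)\in\mathcal J(y)$, we obtain
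\begin{equation}\label{eq:discard}
\PP(M(z)\le-a)\ge\PP(M_*\le-a)-2\rho.
\end{equation}

\noindent\emph{The remaining indices.}
Put $\tilde M=M_*+\sqrt{t\eta}\,\zeta$. Then
\[
\tilde M=\max_{i\in\mathcal J(y)}\big[\ell_i(y)+\sqrt{t(1+\eta)}\,\tilde X_i\big],\qquad
\tilde X_i=\frac{\ip{u_i}G+\sqrt\eta\,\zeta}{\sqrt{1+\eta}}.
\]
Condition on a good $y$. The $\tilde X_i$, $i\in\mathcal J(y)$, are standard normal with nonnegative correlations. The event $\tilde M\le\rho$ says that $\tilde X_i\le c_i$ for all $i\in\mathcal J(y)$, where
\[
c_i=\frac{\rho-\ell_i(y)}{\sqrt{t(1+\eta)}}\le(1+2\rho)\sqrt t.
\]
Replacing the level $\rho$ by $-a-\rho$ lowers all $c_i$ by the same amount, which is at most $(a+2\rho)/\sqrt t$. By Proposition~\ref{prop:pos},
\[
\PP(\tilde M\le-a-\rho\mid y)\ge\PP(\tilde M\le\rho\mid y)^p,\qquad p=e^{(a+2\rho)(1+3\rho)}.
\]
This also holds when $\mathcal J(y)$ is empty. Averaging over $y$ and using Jensen's inequality gives
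\[
\PP(\tilde M\le-a-\rho)\ge\PP(\tilde M\le\rho)^p-\rho.
\]
By the choice of $\eta$,
\[
\PP(M_*\le-a)\ge\PP(\tilde M\le-a-\rho)-\rho,\qquad \PP(\tilde M\le\rho)\ge\PP(M(z)\le0)-\rho .
\]
Together with \eqref{eq:discard}, these inequalities give
\[
\PP(M(z)\le-a)\ge\big(\PP(M(z)\le0)-\rho\big)_+^p-4\rho.
\]
As $\rho\to0$, we have $(x-\rho)_+^p-4\rho\to x^{e^a}$ uniformly on $[0,1]$. So it suffices to take $\rho$ small in terms of $a$ and $\eps$. \qed

\section{Transfer to the sphere}\label{sec:sphere}

Let $\dist$ denote geodesic distance on $\Sn$, with $\dist(x,\emptyset)=\infty$. For $A\subset\Sn$ put
\[
H_A(\psi)=\sigma\{x:\dist(x,A)\ge\psi\}.
\]
In this section $n\to\infty$, possibly along a subsequence, and $\theta=\theta_n\in(0,\pi/2)$ satisfies
\begin{equation}\label{eq:theta}
n\cos^2\theta\to\infty.
\end{equation}
Put $w=(\tan\theta)/n$. Then $w\cot\theta=1/n$, $w\tan\theta\to0$ and $w^2=o(1/n)$. Hence, uniformly for bounded $s$,
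\begin{equation}\label{eq:trig}
\begin{aligned}
\cos(\theta+sw)&=\cos\theta-(s+o(1))\,w\sin\theta=(1+o(1))\cos\theta,\\
\sin(\theta+sw)&=\big(1+s/n+o(1/n)\big)\sin\theta .
\end{aligned}
\end{equation}
In particular $\theta+sw\in(0,\pi/2)$ for large $n$.

\begin{theorem}\label{thm:sphere}
Assume \eqref{eq:theta} and fix $a\ge0$. Then, uniformly in $A\subset\Sn$,
\[
H_A(\theta+aw)\ge H_A(\theta)^{e^a}-o(1).
\]
\end{theorem}

\begin{proof}
If finite sets $A_k\subset A$ increase to a dense subset of $A$, then $H_{A_k}\downarrow H_A$. So we may assume that $A$ is finite and nonempty.

Fix $\rho\in(0,1)$. Fix $\beta\ge1$ so large that Theorem~\ref{thm:gauss} holds with $(a+3\rho,\rho,\beta')$ in place of $(a,\eps,\beta)$, where $\beta'=\beta+\sqrt\beta+1$, and so that
\[
\frac{a+2\rho}\beta\le\frac{a+3\rho}{\beta'},\qquad\Phi(-\beta/2)\le\rho,\qquad\Phi(a/\beta-\sqrt\beta)\le\rho.
\]
The $o(1)$ terms below may depend on these constants, but not on $A$ or on points of the sphere.

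Define $\alpha\in(0,\pi/2)$ by $\sin\alpha=\beta\tan\theta/\sqrt n=\beta w\sqrt n$. By \eqref{eq:theta}, $\alpha=o(\theta)$. Let $(x,y)$ be a uniformly random pair of points at distance $\alpha$. This pair is exchangeable, and each point has law $\sigma$. Given $y$, we can write $x=y\cos\alpha+(G/|G|)\sin\alpha$, with $G$ standard Gaussian in $y^\perp$.

\medskip\noindent\emph{Local coordinates.}
Let $v=y\cos\psi+u_v\sin\psi$, where $u_v\in y^\perp$ is a unit vector, $\psi=\theta+p_vw$, and $p_v$ ranges over a bounded set. Put $X_v=\ip{u_v}G$. Then
\[
\ip xv=\cos\alpha\cos\psi+\beta w\sin\psi\,\frac{\sqrt n}{|G|}\,X_v .
\]
By \eqref{eq:trig}, $(1-\cos\alpha)\cos\psi=(\beta^2/2+o(1))\,w\sin\theta$. For fixed $s$ it follows that
\[
\frac{\cos(\theta+sw)-\cos\alpha\cos\psi}{\beta w\sin\psi}=\frac{p_v-s}\beta+\frac\beta2+o(1).
\]
The event $\big||G|/\sqrt n-1\big|\le n^{-1/4}$ has probability $1-o(1)$. On this event, simultaneously for all such $v$,
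\begin{equation}\label{eq:local}
\dist(x,v)\ge\theta+sw\iff X_v\le\frac{p_v-s}\beta+\frac\beta2+o(1),
\end{equation}
where the error is bounded by a deterministic null sequence.

We deduce that, for fixed real $p,s$ and any $v$ with $\dist(y,v)\le\theta+pw$,
\begin{equation}\label{eq:oneside}
\PP\big(\dist(x,v)\ge\theta+sw\mid y\big)\le\Phi\Big(\frac{p-s}\beta+\frac\beta2\Big)+o(1).
\end{equation}
Indeed, extend a geodesic from $y$ through $v$ to a point $v_0$ at distance $\theta+pw$ from $y$. The open cap of radius $\theta+sw$ about $x$ is geodesically convex and contains $y$. If it misses $v$, it therefore misses $v_0$. Now apply \eqref{eq:local} to $v_0$.

\medskip\noindent\emph{Discarding distant points.}
Put $p_0=\beta^2/2+\beta^{3/2}$ and $A_y=\{v\in A:\dist(y,v)<\theta+p_0w\}$. Condition on an $x$ with $\dist(x,A)<\theta+aw$, and let $v\in A$ be nearest to $x$. Apply \eqref{eq:oneside} with $x$ and $y$ interchanged and with $(p,s)=(a,p_0)$. It shows that $v\notin A_y$ has conditional probability at most $\rho+o(1)$. Hence
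\begin{equation}\label{eq:far}
H_A(\theta+aw)\ge\PP\big(\dist(x,A_y)\ge\theta+aw\big)-\rho-o(1).
\end{equation}

\noindent\emph{The conditional inequality.}
Let $b=e^{a+3\rho}$. We claim that for every $y$,
\begin{equation}\label{eq:cond}
\PP\big(\dist(x,A_y)\ge\theta+aw\mid y\big)\ge\PP\big(\dist(x,A)\ge\theta\mid y\big)^b-\rho-o(1).
\end{equation}
This is trivial if $A_y$ is empty. If $\dist(y,A)\le\theta-\beta^2w$, then \eqref{eq:oneside} bounds the probability on the right by $\Phi(-\beta/2)+o(1)$, and \eqref{eq:cond} follows.

In the remaining case, $p_v\in[-\beta^2,p_0]$ for all $v\in A_y$. Put $h_v=(p_v+\rho)/\beta+\beta/2\le\beta'$. By \eqref{eq:local},
\begin{align*}
\PP\big(\dist(x,A)\ge\theta\mid y\big)&\le\PP\big(X_v\le h_v\ \ \forall v\in A_y\mid y\big)+o(1),\\
\PP\big(\dist(x,A_y)\ge\theta+aw\mid y\big)&\ge\PP\big(X_v\le h_v-(a+2\rho)/\beta\ \ \forall v\in A_y\mid y\big)-o(1).
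\end{align*}
Theorem~\ref{thm:gauss} and the choice of $\beta$ now give \eqref{eq:cond}.

By \eqref{eq:far}, \eqref{eq:cond} and Jensen's inequality, $H_A(\theta+aw)\ge H_A(\theta)^b-2\rho-o(1)$. Since $\rho$ is arbitrary, the theorem follows.
\end{proof}

We record the standard estimates for the measure $\mu(\psi)$ of a cap of radius $\psi<\pi/2$. With $d=n-1$,
\begin{equation}\label{eq:cap}
\mu(\psi)=\frac{d\,|B^d|}{n|B^n|}\int_0^\psi\sin^{d-1}u\,du
=\frac{|B^d|}{n|B^n|}\,\sin^d\psi\int_0^1\frac{d\cdot x^{d-1}}{\sqrt{1-x^2\sin^2\psi}}\,dx.
\end{equation}
Thus $\mu(\psi)/\sin^d\psi$ is increasing. Since $1-x^2\sin^2\psi=(1+(1-x^2)\tan^2\psi)\cos^2\psi$, the last integral lies between $\big(1-\frac{\tan^2\psi}{n+1}\big)/\cos\psi$ and $1/\cos\psi$. Under \eqref{eq:theta}, Stirling's formula and \eqref{eq:trig} therefore give, for fixed $s$,
\begin{equation}\label{eq:capasym}
\mu(\theta)=(1+o(1))\frac{\sin^d\theta}{\sqrt{2\pi n}\,\cos\theta},\qquad\frac{\mu(\theta+sw)}{\mu(\theta)}\to e^s.
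\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection*{The limiting functional}

For $\tau\ge0$ and $\gamma\in[0,\infty]$ put
\[
J(\tau,\gamma)=\int_{-\infty}^0\big(1-e^{-\gamma e^s}\big)e^{\tau s}\,ds+\int_0^\infty e^{-\gamma e^s}e^{\tau s}\,ds.
\]
For $0<\gamma<\infty$,
\[
\partial_\gamma J=\gamma^{-1-\tau}\Big(\int_0^\gamma x^\tau e^{-x}\,dx-\int_\gamma^\infty x^\tau e^{-x}\,dx\Big).
\]
So the minimum over $(0,\infty)$ is attained at $\gamma=\med(1+\tau)$. Call this minimum $j(\tau)$. The function $j$ is continuous on $[0,\infty)$, and $j(0)=J(0,\log2)=\kappa$.

Let $\xi$ be a standard exponential variable. For $\tau>0$ we have $\tau J(\tau,\gamma)=\E|(\xi/\gamma)^\tau-1|$. At $\gamma=\med(1+\tau)$ the contributions of $(\xi/\gamma)^\tau$ from $\{\xi<\gamma\}$ and $\{\xi>\gamma\}$ cancel. Hence
\[
\tau j(\tau)=\PP(\xi<\gamma)-\PP(\xi>\gamma)=\Psi(\tau).
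\]
In particular $\Psi(\tau)/\tau\to\kappa$ as $\tau\to0$. Since $J(\tau,0)=\infty$ and $J(\tau,\infty)=1/\tau$, we have $J(\tau,\gamma)\ge j(\tau)$ for all $\gamma\in[0,\infty]$.

By passing to subsequences, it suffices to prove $\delta(n,N)/\Psi(\tau)\to1$ when $n\to\infty$ and $\tau=\tau(n,N)\to\tau_0\in[0,\infty]$. Assume first that $\tau_0<\infty$. We must then show that $\delta(n,N)/\tau\to j(\tau_0)$.

Put $d=n-1$, and define $\theta\in(0,\pi/2)$ by $\sin^d\theta=1/N$. Then $\tan^2\theta=\tau$, so $\cos\theta$ is bounded away from zero. With $w=(\tan\theta)/n$, \eqref{eq:capasym} gives
\begin{equation}\label{eq:small}
N\mu(\theta+aw)\to0\qquad\text{for every fixed }a.
\end{equation}

\subsection*{The lower bound}

Let $P=\{x:\ip x{v_i}\le b_i,\ 1\le i\le N\}$ with $v_i\in\Sn$ and $b_i\in\R$. Put
\[
f(s)=\sigma\{u:e^{\tau s/n}u\in P\}.
\]
In polar coordinates,
\begin{equation}\label{eq:polar}
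\frac{|P\triangle B^n|}{\tau|B^n|}=\int_{-\infty}^0(1-f(s))e^{\tau s}\,ds+\int_0^\infty f(s)e^{\tau s}\,ds.
\end{equation}

\begin{lemma}\label{lem:dil}
For fixed $a\ge0$ we have $f(s+a)\ge f(s)^{e^a}-o(1)$, uniformly in $P$ and $s$.
\end{lemma}

\begin{proof}
By rescaling $P$ we may take $s=0$. We may assume that all $b_i\ge-1$, since otherwise $f(0)=0$. Let $\mathcal I=\{i:b_i\le\cos\theta\}$, and put $\theta_i=\arccos b_i\in[\theta,\pi]$ for $i\in\mathcal I$. Let $A$ be the union, over $i\in\mathcal I$, of the closed caps with centre $v_i$ and radius $\theta_i-\theta$. For $t\ge0$,
\[
\dist(u,A)\ge\theta+t\iff\dist(u,v_i)\ge\theta_i+t\quad\text{for all }i\in\mathcal I.
\]
In particular $H_A(\theta)\ge f(0)$.

For $\psi\in[\theta,\pi]$ and $u,v\in\Sn$,
\[
\dist(u,v)\ge\psi+aw\quad\Longrightarrow\quad e^{\tau a/n}\ip uv\le\cos\psi .
\]
This is clear if $\ip uv\le0$. Otherwise it holds because $(\log\cos)'\le-\tan\theta$ on $[\theta,\pi/2)$ and $aw\tan\theta=\tau a/n$.

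Use this implication with $\psi=\theta_i$ for $i\in\mathcal I$, and with $\psi=\theta$ for $i\notin\mathcal I$. A union bound over $i\notin\mathcal I$ gives
\[
f(a)\ge H_A(\theta+aw)-N\mu(\theta+aw).
\]
Now apply Theorem~\ref{thm:sphere} and \eqref{eq:small}.
\end{proof}

Take any sequence of such polytopes. Every subsequence has a further subsequence along which $f(0)\to e^{-\gamma}$ for some $\gamma\in[0,\infty]$. Along it, Lemma~\ref{lem:dil} gives
\[
\liminf f(s)\ge e^{-\gamma e^s}\quad(s>0),\qquad\limsup f(s)\le e^{-\gamma e^s}\quad(s<0).
\]
The second inequality comes from $f(0)\ge f(s)^{e^{-s}}-o(1)$. By Fatou's lemma, the lower limit of \eqref{eq:polar} is at least $J(\tau_0,\gamma)\ge j(\tau_0)$. Thus $\liminf\delta(n,N)/\tau\ge j(\tau_0)$.

\subsection*{The upper bound}

Let $\gamma=\med(1+\tau_0)$ and $N'=N-2n$. Since $N=(1+1/\tau)^{d/2}$ grows at least exponentially, $N'/N\to1$. Define $\vartheta$ by $N'\mu(\vartheta)=\gamma$. For small fixed $\eps>0$, \eqref{eq:capasym} shows that $N'\mu$ tends to $0$ at the angle with sine $(1-\eps)\sin\theta$, and to $\infty$ at the angle with sine $(1+\eps)\sin\theta$. Hence $\sin\vartheta/\sin\theta\to1$, and so $\tan^2\vartheta/\tau\to1$.

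Take independent uniform points $v_1,\dots,v_{N'}\in\Sn$, and let
\[
P=[-1,1]^n\cap\{x:\ip x{v_i}\le\cos\vartheta\ \ \forall i\}.
\]
This polytope has at most $N$ facets, contains $(\cos\vartheta)B^n$, and lies in $\sqrt n\,B^n$. A point of norm $r\in[\cos\vartheta,\sqrt n]$ satisfies the random constraints with probability $(1-\Lambda/N')^{N'}$, where $\Lambda=N'\mu(\psi)$ and $\cos\psi=(\cos\vartheta)/r$.

Change variables to $t=\frac d2(1-r^{-2})\cot^2\vartheta$. It ranges over $[-d/2,t_n]$, where $t_n\to\infty$, and
\[
\frac{\sin^2\psi}{\sin^2\vartheta}=1+\frac{2t}d,\qquad nr^{n-1}\,dr=\frac nd\,\tan^2\vartheta\;r^{n+2}\,dt.
\]
Since the cube contains $B^n$,
\[
\frac{\E|P\triangle B^n|}{|B^n|}\le\frac nd\tan^2\vartheta\Big[\int_{-d/2}^0\Big(1-\big(1-\tfrac\Lambda{N'}\big)^{N'}\Big)r^{n+2}\,dt+\int_0^{t_n}e^{-\Lambda}\,r^{n+2}\,dt\Big].
\]
For fixed $t$, we have $r^{n+2}=(1-2t\tan^2\vartheta/d)^{-(n+2)/2}\to e^{\tau_0t}$, and $\Lambda\to\gamma e^t$ by \eqref{eq:capasym}.

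To pass to the limit, recall that $\mu(\psi)/\sin^d\psi$ is increasing. So $\Lambda\le\gamma(1+2t/d)^{d/2}$ for $t\le0$, and the reverse inequality holds for $t\ge0$. For large $n$ this gives the following bounds.
\begin{itemize}
\item For $t\le0$ the integrand is at most $\Lambda\le\gamma e^t$.
\item For $0\le t\le\sqrt n$ it is at most $\exp(Ct-\gamma e^{t/2})$, with $C=C(\tau_0)$.
\item For $\sqrt n\le t\le t_n$ we have $\Lambda\ge\gamma\max(e^{\sqrt n/2},t)$ and $r^{n+2}\le n^n$. This range contributes at most $n^n\exp(-\gamma e^{\sqrt n/2}/2)\int_0^\infty e^{-\gamma t/2}\,dt=o(1)$.
\end{itemize}
By dominated convergence, the bracket tends to $J(\tau_0,\gamma)=j(\tau_0)$. Hence $\limsup\delta(n,N)/\tau\le j(\tau_0)$. This completes the case $\tau_0<\infty$.

\subsection*{The case $\tau_0=\infty$}

Here $\Psi(\tau)\to1$. A simplex inside $B^n$ shows that $\delta(n,N)\le1$. Fix $\tau_1\in(0,\infty)$ and let $N_1=\lceil(1+1/\tau_1)^{d/2}\rceil$. Eventually $N\le N_1$, so $\delta(n,N)\ge\delta(n,N_1)\to\Psi(\tau_1)$. Letting $\tau_1\to\infty$ gives $\delta(n,N)\to1$. \qed

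\section{Partial coverings and circumscribed polytopes}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Independent uniform caps cover measure $1-(1-\lambda/N)^N\to1-e^{-\lambda}$ on average.

For the converse, let $A$ be any set of at most $N$ centres, and define $\theta$ by $\mu(\theta)=\lambda/N$. Under $\sigma$, the variable $\sqrt n\,x_1$ converges in law to $N(0,1)$. So $\mu(\theta)\to0$ implies \eqref{eq:theta}. Fix $a'>a>\max(0,\log\lambda)$, and put $\theta'=\theta-aw$ with $w=(\tan\theta)/n$. The union bound and \eqref{eq:capasym} give
\[
H_A(\theta')\ge1-\lambda e^{-a}-o(1).
\]
By \eqref{eq:trig}, $\theta'$ satisfies \eqref{eq:theta}, and $\theta'+a'(\tan\theta')/n\ge\theta$ for large $n$. Theorem~\ref{thm:sphere}, applied at $\theta'$, gives
\[
H_A(\theta)\ge(1-\lambda e^{-a})^{e^{a'}}-o(1),
\]
uniformly in $A$. Let $n\to\infty$, then $a'\downarrow a$, then $a\to\infty$. We obtain $\liminf_n\inf_AH_A(\theta)\ge e^{-\lambda}$.
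\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
We have
\[
|B^d|^{-2/d}=\frac{d+\log(\pi d)+o(1)}{2\pi e},\qquad\Gamma(1+2/d)=1-\frac{2\gamma_{\rm E}}d+O(d^{-2}).
\]
In view of \eqref{eq:zador}, it suffices to prove $\divv_d|B^d|^{2/d}\ge1-(2\gamma_{\rm E}+o(1))/d$.

For each $n=d+1$, choose $N\ge n+1$ so large that $\mu(\psi)\le n/N$ implies $\cos\psi\ge1-1/n$. By \eqref{eq:gruber} we may also require that some polytope $P\supset B^n$ with at most $N$ facets satisfies
\[
|P\setminus B^n|\le(1+n^{-2})\,\tfrac12\divv_d\,(n|B^n|)^{1+2/d}N^{-2/d}.
\]
Moving the facets inwards, we may assume $P=\{x:\ip xv\le1\ \forall v\in A\}$, where $A\subset\Sn$ has at most $N$ points. The radial function of $P$ is $1/\cos\psi$, where $\psi=\dist(\cdot,A)<\pi/2$. Therefore
\[
|P\setminus B^n|=|B^n|\int(\cos^{-n}\psi-1)\,d\sigma\ge\frac{n|B^n|}2\int\sin^2\psi\,d\sigma.
\]
Let $V=\min(N\mu(\psi),n)$. By \eqref{eq:cap} and the choice of $N$,
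\[
\sin^d\psi\ge\Big(1-\frac1n\Big)\frac{n|B^n|}{N|B^d|}\,V.
\]
Combining the last three displays gives
\[
\divv_d|B^d|^{2/d}\ge\big(1-O(n^{-2})\big)\int V^{2/d}\,d\sigma\ge\big(1-O(n^{-2})\big)\Big(1+\frac2d\int\log V\,d\sigma\Big).
\]
Finally,
\[
\int\log V\,d\sigma=\int_1^\infty\sigma(V\ge\lambda)\,\frac{d\lambda}\lambda-\int_0^1\sigma(V<\lambda)\,\frac{d\lambda}\lambda.
\]
Theorem~\ref{thm:cover} gives $\liminf_n\sigma(V\ge\lambda)\ge e^{-\lambda}$ for each $\lambda>0$. The union bound gives $\sigma(V<\lambda)\le\lambda$ for $\lambda\le1$, so the second integrand is at most $1$. By Fatou's lemma,
\[
\liminf_n\int\log V\,d\sigma\ge\int_1^\infty\frac{e^{-\lambda}}\lambda\,d\lambda-\int_0^1\frac{1-e^{-\lambda}}\lambda\,d\lambda=-\gamma_{\rm E}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{EFR} P. Erd\H os, L. Few and C. A. Rogers, \emph{The amount of overlapping in partial coverings of space by equal spheres}, Mathematika 11 (1964), 171--184.

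\bibitem{GHK} Y. Gorodzha, S. Hoehner and G. Kur, \emph{Approximating the Euclidean ball by polytopes: surprising rates in high dimensions}, arXiv:2610.34651 (2026).

\bibitem{Gru} P. M. Gruber, \emph{Asymptotic estimates for best and stepwise approximation of convex bodies II}, Forum Math. 5 (1993), 521--538.

\bibitem{HK1} S. Hoehner and G. Kur, \emph{A concentration inequality for random polytopes, Dirichlet--Voronoi tiling numbers and the geometric balls and bins problem}, Discrete Comput. Geom. 65 (2021); arXiv:1801.00167.

\bibitem{HK2} S. Hoehner and G. Kur, \emph{On the optimality of random partial sphere coverings in high dimensions}, arXiv:2501.10607.

\bibitem{Kur} G. Kur, \emph{Approximation of the Euclidean ball by polytopes with a restricted number of facets}, Studia Math. 251 (2020), 111--133; arXiv:1705.00210.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

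\bibitem{Leh} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013), 885--899.

\bibitem{Lud} M. Ludwig, \emph{Asymptotic approximation of smooth convex bodies by general polytopes}, Mathematika 46 (1999), 103--125.

\bibitem{LSW} M. Ludwig, C. Sch\"utt and E. Werner, \emph{Approximation of the Euclidean ball by polytopes}, Studia Math. 173 (2006), 1--18.

\bibitem{Naz} F. Nazarov, \emph{On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1807, Springer, 2003, 169--187.

\bibitem{Pan} D. Panchenko, \emph{A note on Talagrand's positivity principle}, Electron. Commun. Probab. 12 (2007); arXiv:0708.2453.

\bibitem{Tal} M. Talagrand, \emph{Mean Field Models for Spin Glasses}, Vols. I and II, Springer, 2011.

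\bibitem{Zad} P. L. Zador, \emph{Asymptotic quantization error of continuous signals and the quantization dimension}, IEEE Trans. Inform. Theory 28 (1982), 139--149.

\end{thebibliography}
\end{document}
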